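\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{conj}[theo]{Conjecture}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\ind}{Ind}
\DeclareMathOperator{\zero}{Zero}
\DeclareMathOperator{\dist}{dist}

\title[Common zeros in every dimension]{Existence of common zeros for commuting vector fields in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bonatti asked whether two commuting vector fields $X,Y$ on a $3$-manifold have a common zero in every compact region $U$ with $\ind(X,U)\neq0$. Positive answers were known for analytic fields, and under assumptions on the collinearity locus or on the dynamics of $Y$.

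We give a positive answer for smooth vector fields with no further assumption. It holds in every dimension $n$, for any number of commuting fields, and for nilpotent Lie algebras of fields. In particular, every smooth action of a connected nilpotent Lie group on a closed manifold of non-zero Euler characteristic has a fixed point. For commuting fields, class $C^{(n+1)^3}$ is enough.

We also show that the regularity has to grow with the dimension: for every even $n\geq4$, some closed $n$-manifold of Euler characteristic $4$ carries two commuting $C^{n-3}$ vector fields without common zeros. The $C^1$ case in dimension $3$ remains open.
\end{abstract}

\maketitle

\section{Introduction}

For a single flow, the existence of fixed points can be read from topology: a vector field vanishes somewhere in any region where its Poincar\'e--Hopf index is not zero. It is an old question whether the same topological data force several commuting flows to have a fixed point in common.

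On surfaces they do. Lima \cite{Lima} proved that commuting vector fields on a compact surface of non-zero Euler characteristic have a common zero. Plante \cite{Plante} extended this to connected nilpotent Lie groups. He also showed that the solvable group of orientation-preserving affine maps of the line acts smoothly without fixed points on every compact surface. Hirsch \cite{H1} gave a local version of Plante's theorem, in terms of the index.

In higher dimensions the general results are of two kinds:
\begin{itemize}
\item Molino and Turiel \cite{MT} found orbits of small dimension for actions of $\R^k$ on manifolds of non-zero Euler characteristic;
\item common zeros were found for \emph{analytic} commuting fields, by Bonatti \cite{Bo} for two fields in dimension at most $4$, and by Hirsch \cite{H2} for any number of fields in dimension $3$.
\end{itemize}
Write $\ind(X,U)$ for the index of $X$ in a compact set $U$ on whose boundary $X$ does not vanish. Bonatti's result is the following.

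\begin{theo}[Bonatti \cite{Bo}]
If $X,Y$ are commuting analytic vector fields on a manifold of dimension at most $4$ and $\ind(X,U)\neq0$, then $X$ and $Y$ have a common zero in $U$.
\end{theo}

The problem of removing analyticity was raised in \cite{Bo} and became a conjecture in \cite{BS}.

\begin{conj}\label{conj}
The same conclusion holds for commuting $C^1$ vector fields on a $3$-manifold.
\end{conj}

Bonatti and Santiago \cite{BS} proved it when the set of points of $U$ where $X$ and $Y$ are collinear lies in a closed $C^1$ surface. Alvarez, Bonatti and Santiago \cite{ABS} proved it for $C^3$ fields in two cases: when every periodic orbit of $Y$ in that set has a multiplier of modulus different from $1$, and when $Y$ preserves a transverse $C^3$ plane field. To our knowledge the conjecture was open for $C^\infty$ fields. Hirsch \cite{H1} asked whether Bonatti's theorem extends to more fields or to dimensions above $4$. He also asked whether a connected nilpotent group can act without fixed points on a compact manifold of dimension above $2$ and non-zero Euler characteristic.

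Our first result settles these questions for smooth fields. For integers $n,s\geq1$ put
\[
m=sn+1,\qquad r(n,s)=m+nm^2(m-n).
\]

\begin{maintheorem}\label{A}
Let $\g$ be a finite-dimensional nilpotent Lie algebra of step at most $s$, acting on an $n$-manifold $M$ by vector fields of class $C^{r(n,s)}$. Let $U\subset M$ be a compact set which contains no common zero of $\g$. Then every $X\in\g$ is a uniform limit on $U$ of continuous vector fields without zeros in $U$. In particular, if $\zero(X)\cap\partial U=\emptyset$, then
\[
\ind(X,U)=0.
\]
\end{maintheorem}

Commuting fields correspond to $s=1$, where $r(n,1)=(n+1)(n^2+n+1)\leq(n+1)^3$.

\begin{coro}\label{cor}
\begin{enumerate}
\item Let $\mathcal F$ be any family of pairwise commuting $C^{r(n,1)}$ vector fields on an $n$-manifold. If $\ind(X,U)\neq0$ for some $X\in\mathcal F$, then $U$ contains a common zero of $\mathcal F$. In particular, Conjecture~\ref{conj} holds for fields of class $C^{52}$.
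\item Every $C^\infty$ action of a connected nilpotent Lie group, for instance of $\R^k$, on a closed manifold of non-zero Euler characteristic has a fixed point.
\end{enumerate}
\end{coro}

By Plante's example, ``nilpotent'' cannot be replaced by ``solvable''. One would like instead to lower the regularity to $C^1$ in all dimensions. Our second result shows that this is impossible.

\begin{maintheorem}\label{B}
For every even $n\geq4$ there is a closed $n$-manifold of Euler characteristic $4$ carrying two commuting vector fields of class $C^{n-3}$ without common zeros.
\end{maintheorem}

Replacing $X$ by $X+z\,\partial_z$ on $M\times\R$ preserves the index and gives local examples in odd dimensions. Hence the analogue of Conjecture~\ref{conj} is false in every dimension $n\geq4$.

Unlike the proofs in \cite{Bo,BS,ABS}, the proof of Theorem~\ref{A} makes no study of the collinearity locus. From these papers we keep the idea of moving $X$ inside the space of fields which commute with it, but we let the new field vary slowly with time. The other ingredient is Yomdin's method for quantitative Sard theorems \cite{Y,YC}. The examples of Theorem~\ref{B} use a wandering tube whose cross-sections shrink at a Diophantine rate, in the spirit of the counterexamples of Schweitzer \cite{Sw} and Harrison \cite{Ha} to the Seifert conjecture.

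The sections are arranged as follows.
\begin{itemize}
\item Section~\ref{s.idea} explains the two arguments informally.
\item Section~\ref{s.notation} fixes notation and states the classical facts we need.
\item Section~\ref{s.slow} defines slow solutions and proves a Sard-type statement for them.
\item Section~\ref{s.remove} removes the zeros of a field when there are no slow solutions.
\item Section~\ref{s.A} uses nilpotency to exclude slow solutions, and proves Theorem~\ref{A}.
\item Section~\ref{s.B} proves Theorem~\ref{B}.
\end{itemize}

Let us say plainly what is not proved here. Conjecture~\ref{conj} in class $C^1$ remains open, and Theorem~\ref{A} does not recover the results of \cite{BS,ABS} at their level of regularity. For even $n\geq4$, the least integer regularity which forces common zeros of commuting fields lies between $n-2$ and $(n+1)^3$, and we do not determine it. The construction of Theorem~\ref{B} needs $r<n-2$, so $C^1$ in dimension $3$ is exactly its borderline case.

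\section{Idea of the proof}\label{s.idea}

\subsection*{Slow solutions}
Choose a polynomial path $\xi(\tau)$ in $\g$ with $\xi(0)$ close to $X$, and consider the equation $\eps y'=\xi(\tau)(y)$ for small $\eps$. Most solutions are very fast. Call a solution \emph{slow to order $j$} if its first $j$ derivatives at $\tau=0$ have norm at most $1$. Such a solution follows an approximate zero of the moving field.

\subsection*{Most paths are regular}
For most paths $\xi$, slow solutions are stable: any infinitesimal change of $\xi$ can be compensated by a change of the initial point, at the cost of a factor $L$. The factor $L$ is a negative power of $\eps$, with an exponent which is small when the fields are very smooth.

\subsection*{A non-zero index produces slow solutions}
One particular change of $\xi$ is the translation of time. Compensating it gives a vector field $Z$ with the following property: if the solution through a zero of $\xi(0)-\eps Z$ is slow to order $j$, then it is slow to order $j+1$. So either this perturbation of $X$ has no zeros, or some solution is slow to order $m$. Commutation has not been used so far.

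\subsection*{Commutation forbids them}
Suppose that $\g$ is abelian and that $Y\in\g$ does not vanish at the initial point. Adding $q(\tau)Y$ to $\xi(\tau)$ pushes the solution along the flow of $Y$ for the long time $\eps^{-1}\int_0^\tau q$. We can use $n+1$ independent polynomials $q$, while the initial point has only $n$ degrees of freedom to compensate them. This contradicts stability.

\subsection*{The examples}
In polar coordinates, the translations of the plane are determined by the radial field $V=\partial_R$ and the function $a=1/R$, and they commute because $Va=-a^2$. We solve this equation on a compact manifold by winding up a tube, of width $t^{-\beta}$ at time $t$, on which $a$ is of order $1/t$. If the cross-section has dimension $d=n-2$, there is room for the tube when $\beta d>1$, and the result is $C^r$ when $\beta r<1$.

\section{Notations and definitions}\label{s.notation}

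The manifold $M$ is smooth and has no boundary. We embed it in some $\R^N$, so that vector fields are maps $M\to\R^N$ and $[\xi,\zeta]=D\zeta\cdot\xi-D\xi\cdot\zeta$. An \emph{action} of $\g$ by $C^r$ fields is a linear map from $\g$ to the $C^r$ vector fields which preserves brackets. We write $\xi(x)$ for the value at $x$ of the field associated with $\xi\in\g$. The algebra has \emph{step at most $s$} if all iterated brackets of $s+1$ elements vanish. We fix Euclidean norms on $\g$ and $\g^m$.

\subsection{The Poincar\'e--Hopf index}
Suppose that $X$ does not vanish on $\partial U$. Then $\ind(X,U)$ is the sum of the indices of the zeros in $U$ of any $C^0$-close field with finitely many zeros there. In particular, it vanishes if $X$ is a uniform limit on $U$ of fields without zeros. If $M$ is closed, then $\ind(X,M)=\chi(M)$. We also use Hopf's theorem that a map of degree zero from $S^d$ to itself extends to the ball. See \cite{Mi}.

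\subsection{Semialgebraic sets}
We use three standard facts \cite[Chapters 2, 3, 6 and 7]{vdD}.
\begin{enumerate}
\item[(S1)] A set defined by polynomial inequalities, logical connectives and quantifiers over real variables is semialgebraic.
\item[(S2)] If $A\subset\R^a\times\R^b$ is semialgebraic, then $A$ contains the graph of a semialgebraic map defined on the projection of $A$ to $\R^a$.
\item[(S3)] Let $g$ be a semialgebraic map from $D\subset\R^a\times\R$ to $\R^b$. There is an integer $C_0$ such that every fiber $\{t:(z,t)\in D\}$ is a union of at most $C_0$ points and open intervals, on each of which all coordinates of $g(z,\cdot)$ are $C^1$ and monotone.
\end{enumerate}
The next lemma is a one-parameter form of Yomdin's estimate for near-critical values \cite{Y,YC}.

\begin{lemm}\label{l.poly}
Given $n,b,e$, there is a constant $C$ with the following property. Let $P\colon\R^n\times\R\to\R^b$ be a polynomial map of degree at most $e$, and let $K,L>0$. Let $B$ be the set of $t\in\R$ for which some $u\in\R^n$ satisfies
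\[
|P(u,t)|\leq K\qquad\text{and}\qquad |DP(u,t)(w,1)|>L\quad\text{for all }w\in\R^n.
\]
Then $B$ has length at most $CK/L$.
\end{lemm}

\begin{proof}
Regard $K$, $L$ and the coefficients of $P$ as parameters. By (S1) and (S2) we can choose such a point $u(t)$ for $t\in B$, semialgebraically in $t$ and in the parameters. Put $c(t)=P(u(t),t)$. By (S3), $B$ is a union of at most $C_0=C_0(n,b,e)$ points and intervals, on which $u$ is $C^1$ and the coordinates of $c$ are monotone. On such an interval $\int|c'|\leq2bK$, whereas $|c'|=|DP(u,t)(u',1)|>L$. So its length is at most $2bK/L$.
\end{proof}

\section{Slow solutions}\label{s.slow}

In Sections~\ref{s.slow}--\ref{s.A}, $\g$ acts by $C^r$ fields with $r=r(n,s)$, the set $U\subset M$ is compact, and $Q$ is a fixed ball in $\g^m$. The letters $C$, $c$ denote positive constants which depend only on these data. They never depend on $x\in U$, on $p\in Q$, or on the parameters $\eps,\la\in(0,1]$ introduced below.

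\subsection{The jets of the solutions}
For $p=(p_0,\dots,p_{m-1})\in\g^m$ and $x\in M$, let $y(\tau)$ be the local solution of
\begin{equation}\label{e.ode}
\eps y'=\xi_p(\tau)(y),\qquad y(0)=x,\qquad\text{where}\quad \xi_p(\tau)=\sum_{j=0}^{m-1}\frac{(\la\tau)^j}{j!}\,p_j .
\end{equation}
Define
\[
F_i(x,p)=y^{(i)}(0)\in\R^N,\qquad 0\leq i\leq m.
\]
Let $\sigma p=(p_1,\dots,p_{m-1},0)$. The path $\xi_p(\tau+\cdot)$ is the one associated with $e^{\la\tau\sigma}p$, so $y^{(i)}(\tau)=F_i(y(\tau),e^{\la\tau\sigma}p)$. Differentiating at $\tau=0$ gives
\begin{equation}\label{e.rec}
F_0(x,p)=x,\qquad F_{i+1}(x,p)=DF_i(x,p)\big(\eps^{-1}p_0(x),\,\la\sigma p\big).
\end{equation}
By induction, $F_i$ is a polynomial in $p$ of degree at most $i$. Its coefficients are $C^{r-i+1}$ functions of $x$, whose $C^{r-i+1}$ norms on a fixed compact neighborhood of $U$ are at most $C\eps^{-i}$.

\begin{defi}
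For $0\leq j\leq m$, the \emph{slow set of order $j$} is
\[
S_j(p)=\{x\in U:\ |F_i(x,p)|\leq1\text{ for }1\leq i\leq j\}.
\]
These are compact sets, and $U=S_0(p)\supset S_1(p)\supset\dots\supset S_m(p)$.
\end{defi}

\begin{defi}
The parameter $p$ is \emph{$L$-regular} if, for all $j\leq m$, $x\in S_j(p)$ and $q\in\g^m$, there is $v\in T_xM$ such that
\[
|DF_i(x,p)(v,q)|\leq L|q|\qquad\text{for }0\leq i\leq j.
\]
\end{defi}

\subsection{Existence of regular parameters}

\begin{prop}\label{p.sard}
There is $C_1\geq1$ such that, for all small $\eps$ and all $\la\in(0,1]$, the ball $Q$ contains an $L$-regular parameter with
\[
L=C_1\,\eps^{-nm/(r-m+1)}.
\]
\end{prop}

\begin{proof}
Put $k=r-m+1$ and $\ell=\eps^{m/k}$. For small $\eps$ we can cover $U$ by the images of at most $C\ell^{-n}$ maps
\[
\varphi\colon[-1,1]^n\to M,\qquad\varphi(u)=\psi(u_0+\ell u),
\]
where $\psi$ belongs to a fixed finite family of local parametrizations with bounded derivatives.

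Fix $\varphi$ and $j\leq m$. Let $H(u,p)=(F_0,\dots,F_j)(\varphi(u),p)$, and let $P(u,p)$ be its Taylor polynomial of degree $k-1$ in $u$ at $u=0$. Then $P$ is a polynomial in $(u,p)$ of degree at most $k+m$. The $u$-derivatives of order $k$ of the coefficients of $H$ are bounded by $C\eps^{-m}\ell^k=C$. Taylor's formula therefore gives
\begin{equation}\label{e.taylor}
|H-P|\leq C,\qquad\|DH-DP\|\leq C\qquad\text{on }[-1,1]^n\times Q.
\end{equation}
Put $\tilde P(u,p)=(u,P(u,p))$. By \eqref{e.taylor} there is a constant $K$ such that $|\tilde P(u,p)|\leq K$ whenever $p\in Q$ and $\varphi(u)\in S_j(p)$.

Let $e$ be a vector of a fixed orthonormal basis of $\g^m$, and let $L'\geq1$. Call $p$ \emph{bad} for $(\varphi,j,e)$ if some $u$ satisfies $|\tilde P(u,p)|\leq K$ and $|D\tilde P(u,p)(w,e)|>L'$ for all $w\in\R^n$. The bad set is semialgebraic. By Lemma~\ref{l.poly} it meets each line parallel to $e$ in a set of length at most $C/L'$. By Fubini's theorem, the union of the bad sets for all triples $(\varphi,j,e)$ meets $Q$ in a set of volume at most $C\ell^{-n}/L'$. If $L'$ is a large constant times $\ell^{-n}$, some $p\in Q$ is bad for no triple.

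For this $p$, let $x\in S_j(p)$ and write $x=\varphi(u)$. For each basis vector $e$ there is $w$ with $|w|\leq L'$ and $|DP(u,p)(w,e)|\leq L'$. By \eqref{e.taylor}, $|DH(u,p)(w,e)|\leq CL'$. So $v=D\varphi(u)w$ satisfies the required inequalities for $q=e$, with $CL'$ in place of $L$. Linear combinations give the result for all $q$.
\end{proof}

\section{Removing the zeros}\label{s.remove}

\begin{prop}\label{p.remove}
Suppose that $p$ is $L$-regular, that $\la L|p|\leq\frac12$, and that $S_m(p)=\emptyset$. Then there is a continuous vector field $Z$ on $U$, with $|Z|\leq1$, such that $p_0-\eps Z$ has no zero in $U$.
\end{prop}

\begin{proof}
For $x\in U$, let $j(x)<m$ be the largest $j$ such that $x\in S_j(p)$. We first construct $Z$ so that
\begin{equation}\label{e.Z}
\big|DF_i(x,p)\big(Z(x),\la\sigma p\big)\big|\leq1\qquad\text{for all }x\in U\text{ and }0\leq i\leq j(x).
\end{equation}
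Fix $x\in U$. Regularity, applied to $q=\la\sigma p$, gives $v\in T_xM$ with $|DF_i(x,p)(v,\la\sigma p)|\leq\frac12$ for $i\leq j(x)$. Extend $v$ to a continuous field $Z_x$ on an open neighborhood $O_x$ of $x$. Take $O_x$ so small that it misses the compact set $S_{j(x)+1}(p)$, and that
\[
|DF_i(z,p)(Z_x(z),\la\sigma p)|\leq1\qquad\text{for }z\in O_x\text{ and }i\leq j(x).
\]
For $z\in O_x\cap U$ we have $j(z)\leq j(x)$, so $Z_x$ satisfies \eqref{e.Z} on $O_x\cap U$. At each point, \eqref{e.Z} is a convex condition on the value of $Z$. A partition of unity therefore produces $Z$. The case $i=0$ of \eqref{e.Z} says that $|Z|\leq1$.

Suppose that $p_0(x)=\eps Z(x)$ for some $x\in U$. By \eqref{e.rec} and \eqref{e.Z},
\[
|F_{i+1}(x,p)|=\big|DF_i(x,p)\big(Z(x),\la\sigma p\big)\big|\leq1\qquad\text{for }0\leq i\leq j(x).
\]
Hence $x\in S_{j(x)+1}(p)$, which contradicts the definition of $j(x)$.
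\end{proof}

\section{Proof of Theorem~\ref{A}}\label{s.A}

\subsection{Varying the path}
For $\eta\in\g$ and $0\leq j<m$, let $\eta^{[j]}\in\g^m$ have $j$-th entry $\eta$ and all other entries zero. The next lemma is the only place where the Lie algebra structure is used.

\begin{lemm}\label{l.var}
Let $p\in Q$, $x\in S_m(p)$ and $|\eta|=1$. For $1\leq i\leq m$ and $0\leq j<m$ put
\[
b_{ij}=\eps\la^{-j}\,DF_i(x,p)(0,\eta^{[j]})\in\R^N.
\]
Then $b_{ij}=0$ for $i\leq j$, $b_{j+1,j}=\eta(x)$, and $|b_{ij}|\leq C\eps^{1-s}$ for all $i,j$.
\end{lemm}

\begin{proof}
Write $\xi=\xi_p(\tau)$, and let $y$ be the solution of \eqref{e.ode}. Let $w(\tau)$ be the derivative of $y(\tau)$ with respect to $p$ in the direction $\eta^{[j]}$, with $x$ fixed. Then $b_{ij}=\eps\la^{-j}w^{(i)}(0)$, and $w$ is the unique solution of the variational equation
\begin{equation}\label{e.var}
\eps w'=D\xi(y)\,w+\frac{(\la\tau)^j}{j!}\,\eta(y),\qquad w(0)=0.
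\end{equation}
Let $\zeta(\tau)\in\g$ solve the linear equation
\[
\eps\zeta'=\frac{(\la\tau)^j}{j!}\,\eta-[\xi,\zeta],\qquad\zeta(0)=0.
\]
Since $[\xi,\zeta]=D\zeta\cdot\xi-D\xi\cdot\zeta$ and $\eps y'=\xi(y)$, the function $\tau\mapsto\zeta(\tau)(y(\tau))$ solves \eqref{e.var}. Hence
\begin{equation}\label{e.w}
w(\tau)=\zeta(\tau)(y(\tau)).
\end{equation}
Define
\[
\zeta_1(\tau)=\frac{\la^j\tau^{j+1}}{\eps\,(j+1)!}\,\eta,\qquad
\zeta_{a+1}(\tau)=-\frac1\eps\int_0^\tau[\xi_p(t),\zeta_a(t)]\,dt .
\]
As $\g$ has step at most $s$, we have $\zeta_{s+1}=0$, and so $\zeta=\zeta_1+\dots+\zeta_s$. Thus $\eps\la^{-j}\zeta$ is a polynomial in $\tau$ whose coefficients are bounded by $C\eps^{1-s}$ and whose lowest term is $\tau^{j+1}\eta/(j+1)!$.

Since $x\in S_m(p)$, the first $m$ derivatives of $y$ at $0$ have norm at most $1$. For each $Y\in\g$, the derivatives of $Y(y(\tau))$ at $0$ of order at most $m$ are therefore bounded by $C|Y|$. The three assertions now follow from \eqref{e.w} and Leibniz's rule.
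\end{proof}

\subsection{There are no slow solutions}

\begin{prop}\label{p.empty}
Suppose that $U$ contains no common zero of $\g$. There is $c_0>0$ such that $S_m(p)=\emptyset$ whenever $p\in Q$ is $L$-regular and
\[
\eps\,(\la^{1-m}L)^{m-n}<c_0.
\]
\end{prop}

\begin{proof}
Let $p\in Q$ be $L$-regular, and suppose that $x\in S_m(p)$. By compactness of $U$ there are a unit vector $\eta\in\g$ and a coordinate function $\pi$ of $\R^N$ such that $|\pi(\eta(x))|\geq c$. Consider the $m\times m$ matrix $B=(\pi(b_{ij}))$. By Lemma~\ref{l.var} it is triangular, with all diagonal entries equal to $\pi(\eta(x))$. Hence
\[
|\det B|\geq c^m.
\]

Let $E\subset\R^m$ be an $n$-dimensional subspace containing the image of the linear map
\[
T_xM\to\R^m,\qquad v\mapsto\big(\pi(DF_i(x,p)(v,0))\big)_{1\leq i\leq m}.
\]
For each $j$, regularity gives $v_j\in T_xM$ with $|DF_i(x,p)(v_j,\eta^{[j]})|\leq L$ for all $i$. So the $j$-th column of $B$ is at distance at most $C\eps\la^{-j}L\leq C\eps\la^{1-m}L$ from $E$.

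Write the columns of $B$ in an orthonormal basis whose first $n$ vectors span $E$. By Lemma~\ref{l.var}, the first $n$ rows then have norm at most $C\eps^{1-s}$. The other $m-n$ rows have norm at most $C\eps\la^{1-m}L$. Since $m-n=(s-1)n+1$, Hadamard's inequality gives
\[
c^m\leq C\,\eps^{(1-s)n}\,(\eps\la^{1-m}L)^{m-n}=C\,\eps\,(\la^{1-m}L)^{m-n}.
\]
We can take $c_0=c^m/C$.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Let $X\in\g$ and $\delta>0$. Take for $Q$ the ball of radius $\delta$ centered at $(X,0,\dots,0)$, and put $K=1+\sup_{p\in Q}|p|$. For small $\eps$, let $L$ be as in Proposition~\ref{p.sard}. It does not depend on $\la$, so we may set $\la=1/(2KL)$. Choose an $L$-regular $p\in Q$. We have
\[
\eps\,(\la^{1-m}L)^{m-n}\leq C\,\eps\,L^{m(m-n)}\leq C\,\eps^{\,1-\frac{nm^2(m-n)}{r-m+1}} .
\]
The exponent is positive, because $r-m+1=nm^2(m-n)+1$. For $\eps$ small enough, Proposition~\ref{p.empty} gives $S_m(p)=\emptyset$. Proposition~\ref{p.remove} then gives a continuous field $p_0-\eps Z$ without zeros in $U$, where $|p_0-X|\leq\delta$ in $\g$ and $|Z|\leq1$. Since $\delta$ and $\eps$ can be taken arbitrarily small, $X$ is a uniform limit on $U$ of such fields.
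\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
(1) If $\mathcal F$ has no common zero in the compact set $U$, then neither does some finite subfamily containing $X$. Apply Theorem~\ref{A} to the abelian algebra it spans.

(2) Apply Theorem~\ref{A} to the infinitesimal action, with $U=M$. A common zero is a fixed point because the group is connected.
\end{proof}

\section{Proof of Theorem~\ref{B}}\label{s.B}

In this section $d=n-2\geq2$ is even and $r=d-1$.

\subsection{Reduction to a Riccati equation}

\begin{lemm}\label{l.riccati}
Let $W$ be a compact $(d+1)$-manifold whose boundary consists of two spheres $S^d$. Let $V$ be a nowhere vanishing $C^r$ vector field and $a$ a $C^r$ function on $W$, with
\[
Va=-a^2.
\]
Suppose that each boundary sphere has a smooth collar $S^d\times[3,3+\delta)$, with second coordinate $R$, on which $(V,a)=\pm(\partial_R,1/R)$. Then some closed $n$-manifold of Euler characteristic $4$ carries two commuting $C^r$ fields without common zeros.
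\end{lemm}

\begin{proof}
On $W\times S^1$, with angular coordinate $\phi$, put
\[
X=\sin\phi\;V+a\cos\phi\;\partial_\phi,\qquad Y=\cos\phi\;V-a\sin\phi\;\partial_\phi .
\]
A direct computation gives $[X,Y]=-(Va+a^2)\,\partial_\phi=0$. There is no common zero, since $\sin\phi\,X+\cos\phi\,Y=V$.

Over each collar, use the coordinates $z=R(\sin\phi,\cos\phi)\in\R^2$. In these coordinates $(X,Y)=\pm(\partial_{z_1},\partial_{z_2})$. So we can glue in $S^d\times\{|z|\leq3\}$ and extend $X$ and $Y$ as constant fields. The resulting closed manifold has Euler characteristic $2\chi(S^d)=4$.
\end{proof}

\subsection{A model on a tube}
We work on $\R\times\R^d$, with coordinates $(t,v)$. Let
\[
A(v)=\exp\Big(-\frac{|v|^2}{1-|v|^2}\Big)\ \text{ for }|v|<1,\qquad A(v)=0\ \text{ for }|v|\geq1.
\]
Let $h\colon\R\to[1,\infty)$ be smooth and even, with $h'(t)\neq0$ for $t\neq0$ and $h(t)=|t|$ for $|t|\geq2$. Let $\psi$ be a smooth function supported in $[-2,2]$ with $\psi(0)=1$. Let $J$ be multiplication by $i$ on $\R^d=\mathbb C^{d/2}$. Define
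\[
a_0=\frac{A}{h},\qquad
V_0=h'\,\partial_t+\Big(\frac{(A-h'^2)(1-|v|^2)^2}{2h\,|v|^2}\,v+\psi\,Jv\Big)\cdot\partial_v .
\]
The quotient $(A-1)/|v|^2$ is smooth, so $V_0$ is smooth outside the segment $I=[-2,2]\times\{0\}$. It has no zero there: $h'\neq0$ for $t\neq0$, and for $t=0$ the vector $Jv$ is non-zero and orthogonal to $v$.

For $|v|<1$ we have $v\cdot\partial_vA=-2|v|^2(1-|v|^2)^{-2}A$ and $Jv\cdot\partial_vA=0$. Hence
\[
V_0a_0=-\frac{h'^2A}{h^2}-\frac{(A-h'^2)A}{h^2}=-a_0^2 ,
\]
and this identity is trivial for $|v|\geq1$.

On $\{|v|<1\}$, the function $R=1/a_0$ is proper, and it has positive derivative along rays from the origin. So $B=\{a_0\geq1/3\}$ is a smooth star-shaped ball, and it contains $I$ in its interior. Since $V_0R=1$, the field $V_0$ points out of $B$, and its flow gives an outer collar of $\partial B$ on which $(V_0,a_0)=(\partial_R,1/R)$.

Finally, for $t\geq2$,
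\begin{equation}\label{e.end}
V_0=\partial_t+\frac1t\,E(v)\cdot\partial_v,\qquad a_0=\frac{A(v)}t,
\end{equation}
where $E\colon\R^d\to\R^d$ is smooth and commutes with orthogonal maps. The same formulas hold for $t\leq-2$ in the coordinate $-t$.

\subsection{Winding up an end of the tube}
Let $T=(\R/\Z)^{d-1}\times\mathbb C$, with coordinates $(y,\zeta)$, and let $T_0=\{|\zeta|\leq1\}$. Let $D=\{|v|\leq2\}\subset\R^d$.

\begin{lemm}\label{l.wind}
There are $t_0\geq2$, a smooth proper embedding $\Psi\colon[t_0,\infty)\times D\to T\setminus T_0$ accumulating only on $T_0$, and a neighborhood $T_1$ of $T_0$ with the following property. There are a nowhere vanishing $C^r$ field $V_1$ and a $C^r$ function $a_1\geq0$ on $T_1$ such that $(V_1,a_1)=\Psi_*(V_0,a_0)$ on $T_1\cap\Psi(\{|v|<3/2\})$, and $a_1=0$ on the rest of $T_1$.
\end{lemm}

\begin{proof}
Choose a badly approximable vector $\omega\in\R^{d-1}$ (see \cite[Chapter II]{Sc}): for some $c>0$,
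\[
\dist(k\omega,\Z^{d-1})\geq c\,k^{-1/(d-1)}\qquad\text{for all integers }k\geq1.
\]
Choose exponents with
\[
\frac1d<\beta<\frac1{d-1},\qquad0<\alpha<\beta d-1.
\]
Note that $\alpha<\beta$. Write $\zeta=(1+x)e^{2\pi iz}$ and $v=(v',v_d)$. In the coordinates $(y,z,x)$, put
\[
\Psi(t,v)=\big(t\omega+t^{-\beta}v',\ \ t,\ \ t^{-\alpha}+t^{-\beta}v_d\big).
\]
For large $t_0$ this is a proper immersion into $T\setminus T_0$, and $x\to0$ as $t\to\infty$.

\emph{Injectivity.} Suppose that $\Psi(t,v)=\Psi(\tilde t,\tilde v)$ with $t\leq\tilde t$. Comparing $z$ gives $\tilde t=t+k$ for an integer $k\geq0$. If $k=0$, then $v=\tilde v$. If $k\geq1$, comparing $y$ gives $\dist(k\omega,\Z^{d-1})\leq4t^{-\beta}$, and hence $k\geq c'\,t^{\beta(d-1)}$. Since $\beta(d-1)<1$, it follows that
\[
t^{-\alpha}-(t+k)^{-\alpha}\geq c''\,t^{\beta(d-1)-1-\alpha}.
\]
For large $t_0$ this exceeds $4t^{-\beta}$, because $\alpha<\beta d-1$. So the $x$-coordinates differ, a contradiction.

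\emph{The extension.} The field $\Omega=\omega\cdot\partial_y+\partial_z$ is smooth and nowhere zero on $T$. By \eqref{e.end}, the difference $\Psi_*V_0-\Omega$ has no $z$-component, and its $(y,x)$-component is
\[
t^{-1-\beta}\big(E(v)-\beta v\big)-\big(0,\alpha t^{-1-\alpha}\big).
\]
Let $\rho$ be a smooth function on $D$, equal to $1$ for $|v|\leq3/2$ and to $0$ near $\partial D$. On the image of $\Psi$ put
\[
V_1=\Omega+\rho(v)\,(\Psi_*V_0-\Omega),\qquad a_1=A(v)/t,
\]
and put $(V_1,a_1)=(\Omega,0)$ elsewhere. Let $T_1$ be a neighborhood of $T_0$ which misses $\Psi(\{t\leq t_0+2\})$. On the image of $\Psi$ the $z$-component of $V_1$ is $1$, so $V_1$ has no zero.

\emph{Regularity.} As functions of $(t,v)$, both $a_1$ and the components of $V_1-\Omega$ are $O(1/t)$, together with all their derivatives. Locally, the inverse of $\Psi$ is given by a real lift $t$ of $z$ and by $v=t^\beta(y-t\omega,\,x-t^{-\alpha})$. Its derivatives of every positive order are $O(t^\beta)$. By the chain rule, the derivatives of order $j\leq r$ of $a_1$ and $V_1-\Omega$ with respect to $(y,z,x)$ are $O(t^{\beta r-1})$, and $\beta r<1$.

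Now take a partition of unity in $t$ made of the integer translates of one smooth function. It writes $a_1$ and $V_1-\Omega$ on $T_1$ as series of smooth terms, whose supports have bounded overlap and whose $C^r$ norms tend to zero. These series converge in $C^r$.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem~\ref{B}]
The manifold $T$ is diffeomorphic to an open subset of $\R^{d+1}$. Take four disjoint copies of it in the sphere $S^{d+1}$, each containing a half-tube given by Lemma~\ref{l.wind}. The copies of $T_0$ are tubular neighborhoods of submanifolds of codimension $2$, so their complement $W'$ is connected.

Since $d+1\geq3$, we can join the four half-tubes in pairs by thickening two disjoint arcs in $W'$. If necessary we first compose a half-tube with a reflection in $v$, which does not change \eqref{e.end}. We obtain two disjoint proper embeddings
\[
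\Psi^\pm\colon\R\times D\to W'
\]
whose ends are the four half-tubes, parametrized by $|t|$. Let $\Gamma$ be the union of the four copies of $T_0$ and of the two sets $\Psi^\pm(\{|v|\leq1\})$. It is compact. Its complement is connected, because the axes of the tubes have codimension $d\geq2$ in $W'$.

On $\Psi^\pm(\{|v|<3/2\}\setminus I)$ put $(V,a)=\pm\Psi^\pm_*(V_0,a_0)$. On a small neighborhood of each copy of $T_0$ put $(V,a)=\pm(V_1,a_1)$, with the sign of the tube which ends there. These definitions agree. Extend $a$ by zero outside $\Gamma$.

The field $V$ points out of the ball $B^+=\Psi^+(B)$ and into the ball $B^-=\Psi^-(B)$. Redefine it inside these balls so that it has just one zero in each, a source and a sink respectively. Their indices are $1$ and $(-1)^{d+1}=-1$. Then extend $V$ from a neighborhood of $\Gamma$ to a $C^r$ field on $S^{d+1}$ with finitely many zeros. Since $\chi(S^{d+1})=0$, the indices of the zeros outside $\Gamma$ add up to zero. The complement of $\Gamma$ is connected, so these zeros lie in one ball disjoint from $\Gamma$. By Hopf's theorem we can remove them by changing $V$ inside this ball.

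Let $W=S^{d+1}\setminus\operatorname{int}(B^+\cup B^-)$. On $W$, the field $V$ is $C^r$ and has no zero, and $a$ is $C^r$. Where $a\neq0$, the equation $Va=-a^2$ holds by the model, since it is invariant under $(V,a)\mapsto(-V,-a)$. Near a point where $a=0$, the function $a$ does not change sign, so $da=0$ at that point and the equation holds there too. The boundary of $W$ has the required collars. Lemma~\ref{l.riccati} concludes the proof, as $r=n-3$.
\end{proof}

\end{document}
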